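\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\bg}{\mathbf g}
\newcommand{\bT}{\mathbf T}
\newcommand{\e}{\varepsilon}
\newcommand{\tO}{\tilde O}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Blow-up of real defocusing waves]{Blow-up of real solutions of the defocusing wave equation in dimension four and higher}
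\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the defocusing equation $u_{tt}-\Delta u+u^p=0$ for a real scalar field on $\R^d$, $d\ge4$. We show that for every sufficiently large odd $p$ there are smooth, compactly supported data whose solution blows up in finite time. Near the singularity the solution oscillates faster and faster. It is turned back by one dimensional Liouville bubbles lying on infinitely many spacelike hypersurfaces, which are level sets of an almost free wave.
\end{abstract}
\maketitle

\section{Introduction}

This paper establishes finite time blow-up for the defocusing wave equation
\begin{equation}\label{nlw}
u_{tt}-\Delta u+u^p=0,\qquad x\in\R^d .
\end{equation}
The unknown $u$ is a real scalar, $d\ge4$, and $p$ is a large odd integer.

Let us first recall what is known about global existence. Data in $C_c^\infty$ give a unique smooth solution, which can be continued as long as it stays bounded \cite{So}. The energy is positive and conserved, and for $p\le\frac{d+2}{d-2}$ this leads to a global theory \cite{J,St,Gr,SS}. For larger $p$ the energy gives no control of small scales. Whether a smooth solution can then become singular is a long-standing question, see \cite{B,T}. It has been answered for systems and for complex valued solutions but, to our knowledge, not for real ones.

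Our solutions are modulations of the periodic function $w$ given by
\begin{equation}\label{w}
w''+f(w)=0,\quad w(0)=1,\quad w'(0)=0,\qquad\text{where } f(w)=\tfrac2p\,w^p .
\end{equation}
We denote its period by $4L$, and we set $\mu=\frac2{p-1}$ and $\e=2\mu$. The phase of the modulation is of the following kind.

\begin{definition}
Let $\gamma>0$, and let $F$ be even, positive and analytic near $[-1,1]$. We call $H(t,x)=t^{-\gamma}F(|x|/t)$ a focusing phase if, for $t>0$ and $|x|\le t$,
\begin{equation}\label{phase}
\omega^2:=H_t^2-|\nabla H|^2>0,\qquad \partial_t(\omega^\e H_t)-\operatorname{div}(\omega^\e\nabla H)=0 .
\end{equation}
\end{definition}

The main statement relies on the next lemma.

\begin{lemma}\label{lem:phase}
For $d\ge4$ and large $p$ there is a focusing phase with $F(0)=1$ and $\gamma=\frac d2-\frac{11}6+O(1/p)$.
\end{lemma}

In Section \ref{sec:approx} we also show that $F$ is holomorphic within a distance of order $p^{-3/2}$ from $[-1,1]$. With this phase, and with time reversed so that the singularity lies at $t=0$, our result reads as follows.

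\begin{theorem}\label{main}
For each $d\ge4$ there is $p_0(d)$ such that the following hold for every odd $p\ge p_0(d)$.
\begin{itemize}
\item[(i)] For some $T,\delta>0$, equation \eqref{nlw} has a real, radial, $C^\infty$ solution in $\{0<t\le T,\ |x|<(1+\delta)t\}$ such that, uniformly as $t\to0$,
\begin{equation}\label{asym}
u=\Big(\frac{2\omega^2}p\Big)^{\frac1{p-1}}\big(w(H)+O(t^{\gamma/2})\big).
\end{equation}
In particular $u(t,0)$ oscillates with amplitude comparable to $t^{-2(1+\gamma)/(p-1)}$.
\item[(ii)] There are real, radial data in $C_c^\infty(\R^d)\times C_c^\infty(\R^d)$ for which the smooth solution of \eqref{nlw} has a finite life span $T_*$, and $\limsup_{t\to T_*}\|u(t)\|_{L^\infty}=\infty$.
\end{itemize}
If the data in {\rm(ii)} are not required to be radial, then $p_0(4)$ serves for all $d\ge4$.
\end{theorem}

We do not compute $p_0$ and we make no claim of stability. The case $d=3$ is not reached, since the exponent $\gamma$ in Lemma \ref{lem:phase} would be negative.

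We turn to earlier work. Kenig and Merle \cite{KM} and Killip and Visan \cite{KV} proved global existence in various supercritical cases, assuming that the critical Sobolev norm stays bounded. Tao \cite{T} found blow-up for a defocusing wave system with $40$ components and a specially designed potential. Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} obtained blow-up for the defocusing Schr\"odinger equation from imploding compressible fluids. The closest results are those of Shao, Wei and Zhang \cite{SWZ1,SWZ2}, who constructed \emph{complex valued} blow-up for the wave equation when $d=4$, $p\ge29$ or $d\ge5$, $p\ge17$, and of Buckmaster and Chen \cite{BC}, who did so for $d=4$, $p=7$. Equation \eqref{phase} is the relativistic Euler equation of those papers. Its use for wave blow-up, the self-similar ansatz and the first smooth profiles are due to \cite{SWZ1,SWZ2}. We construct the profile again because we need its behaviour in the complex domain as $p\to\infty$.

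In the complex case the carrier wave is $e^{iH}$, which has constant modulus. The real carrier $w(H)$ leads to the same phase equation, by the formal theory of Whitham and Luke \cite{W,Lu}. However, its linearization is a Hill equation with bands of instability. Lebeau \cite{Le} used this instability to prove loss of regularity for \eqref{nlw}. In our setting it can amplify errors like $\exp(ct^{-\gamma})$, so an approximate solution with error $O(t^\infty)$ cannot be corrected by the usual energy method.

Our starting point is the paper of Kowalczyk, Pistoia and Vaira \cite{KPV} on the planar Liouville equation. Their solutions are nearly harmonic away from a curve. Along the curve they carry the line bubble $\log(2\sech^2\theta)$, which reverses the normal derivative, and the curve is a level set of a single harmonic function. We transfer this picture to Minkowski space. As $p\to\infty$, equation \eqref{phase} becomes the free wave equation and
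\[
\log2+p(w-1)\to\log(2\sech^2\theta)
\]
(compare \cite{Gro} for this limit in an elliptic problem). Thus \eqref{asym} consists of almost free waves, separated by line bubbles on the hypersurfaces $\{H\in2L\mathbb Z\}$. The inner linear operator is close to that of \cite{KPV}, with the sign of its tangential part reversed. The potential $2\sech^2\theta$ is reflectionless, and from this we deduce that the unstable modes of wave number $k$ grow at a rate $O(p^{-2}\log p)|k|$ only.

The proof sets this rate against the analyticity of the phase. We take $H$ as the time variable and work with functions that are holomorphic along its level sets. The self-similar flow expands the complex domain, and this damps the wave number $k$ at a rate at least $cp^{-3/2}|k|$. For large $p$ the damping wins. The linearized evolution is then asymptotically compact, and a fixed point argument applies. That expanding maps give compact operators on spaces of holomorphic functions is an idea of Ruelle \cite{R}. The cubic law at the sonic point in Section \ref{sec:approx} is the familiar profile of shock formation for Burgers' equation \cite{EF}.

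The plan is as follows. Section \ref{sec:approx} constructs the phase and the initial approximation. Sections \ref{sec:mod} and \ref{sec:inner} treat the two linear problems that govern the slow modulations and the fast oscillation. Section \ref{sec:proof} contains the fixed point argument.

\section{The approximate solution}\label{sec:approx}

The constants in the estimates of this section depend only on $d$.

\subsection{Existence of the phase}
Put $n=d-1$, $r=|x|$, $Z=r/t$ and $m=(1+\e)(1+\gamma)$. We look for $F$ in the form $F=\exp\int_0^Z\gamma V/(1-ZV)\,dZ$. Then
\[
-H_t=t^{-1-\gamma}\Xi,\quad H_r=t^{-1-\gamma}\Xi V,\quad \Xi=\frac{\gamma F}{1-ZV},\quad \frac{\Xi'}{\Xi}=\frac{(1+\gamma)V+ZV'}{1-ZV}.
\]
If $|V|<1$, then \eqref{phase} says that $(V-Z)\big(\log[\Xi^{1+\e}(1-V^2)^{\e/2}]\big)'+V'+nV/Z=m$. Multiplying by $Z(1-ZV)$ we get
\begin{equation}\label{ode}
PV'=Q,\qquad P=Z\Big(1-Z^2-\e\frac{(Z-V)^2}{1-V^2}\Big),\qquad Q=mZ(1-V^2)-nV(1-ZV).
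\end{equation}
Hence Lemma \ref{lem:phase} is a consequence of the following.

\begin{lemma}\label{lem:V}
Let $m_0=\frac n2-\frac13$. For small $\e>0$ there is $m=m_0+O(\e)$ for which \eqref{ode} has an odd solution $V$, real on the real axis and holomorphic in the $c\e^{3/2}$-neighbourhood of $[-1,1]$. In this neighbourhood
\[
|V|\le1-c,\qquad |\im V|\le C\e^{1/2},\qquad \re g\ge c,\quad\text{where } g=1-\frac{1-Z^2}{1-V^2}V' .
\]
\end{lemma}

\begin{proof}
We use the Briot--Bouquet theorem \cite{H}. It states that if $\mathcal G(\xi,\eta)$ is holomorphic, $\mathcal G(0,0)=0$ and $\mathcal G_\eta(0,0)$ is not a positive integer, then $\xi\eta'=\mathcal G$ has a unique holomorphic solution with $\eta(0)=0$. This solution depends holomorphically on parameters. At $Z=0$ the theorem applies to \eqref{ode} with $\mathcal G_\eta=-n$. It gives a unique holomorphic solution with $V(0)=0$, which is therefore odd. We call it the regular solution.

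\emph{Step 1: the free wave.} Let $\e=0$ and $m=m_0$, so that $\gamma=\frac n2-\frac43>0$. The regular solution is $V=F'/(\gamma F+ZF')$, where $F={}_2F_1(\frac\gamma2,\frac{\gamma+1}2;\frac d2;Z^2)$ has positive Taylor coefficients. By Gauss' connection formula, $F=F_1+(1-Z)^{4/3}F_2$ with $F_1,F_2$ holomorphic near $1$. Here $F_2(1)>0$, because $\Gamma(-4/3)>0$. So $V$ is a holomorphic function of $(1-Z)^{1/3}$ with negative derivative at $0$, and $V_0=V(1)\in(0,1)$. Inverting,
\[
Z=1+A_0(V-V_0)^3+\dots,\qquad A_0>0 .
\]
From $Q(1,V_0)=0$ we get $V_0=m_0/(n-m_0)$.

Next put $v=(Z-V)/(1-ZV)$, and let a dot denote the derivative in $\varsigma=\artanh Z$. Equation \eqref{ode} becomes $\dot v=\gamma v^2-nv\coth\varsigma+n-\gamma$, with $v(0)=0$ and $\dot v(0)=(n-\gamma)/d>0$. At a first zero of $\dot v$ we would have $\ddot v=nv/\sinh^2\varsigma>0$, which is impossible. Hence $0\le V\le Z$ and $g=\dot v/(1-v^2)>0$ on $[0,1)$.

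\emph{Step 2: crossing the sonic point.} At $(Z,V)=(1,V_0)$ and $(m,\e)=(m_0,0)$ we have $P_Z=-2$, $P_V=0$ and $Q_V=-\frac23$. For nearby parameters, $P$ and $Q$ therefore have a common zero $(Z_*,V_*)$, which is analytic in $(m,\e)$. Put $\xi=V-V_*$ and substitute
\[
Z=Z_*+c_1\xi+c_2\xi^2+\xi^3\eta(\xi)
\]
in $QZ_\xi=P$. Since $P_Z/Q_V$ is close to $3$, the orders $\xi$ and $\xi^2$ determine $c_1$ (the root near $0$) and $c_2$ as analytic functions of $(m,\e)$. What remains is
\[
\xi\eta'=(\varkappa-3)\eta+c_3+\xi\,\mathcal G_1(\xi,\eta),\qquad \varkappa=\frac{P_Z-c_1Q_Z}{Q_V+c_1Q_Z}\Big|_{(Z_*,V_*)} .
\]
Here $c_3=c_3(m,\e)$ is analytic, and $\mathcal G_1$ is holomorphic in all variables and parameters for bounded $\eta$ and small $\xi$. When $\e=0$ the line $Z=1$ is invariant. In that case $Z_*=1$, $c_1=c_2=c_3=0$ and $\varkappa=2/(n-2m)$.

For $(A,\e)$ near $(A_0,0)$ we can thus solve $(\varkappa-3)A+c_3=0$ for $m=m(A,\e)$, with $m(A,0)=m_0$. The Briot--Bouquet theorem gives a solution $\eta(\xi;A,\e)$ with $\eta(0)=A$, holomorphic on a fixed disc. For $(A,\e)=(A_0,0)$ it describes the curve of Step 1.

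Fix a small $\xi_0>0$, and compare the values of $Z$ at which this curve and the regular solution cross the line $V=V_0-\xi_0$. At $(A_0,0)$ the two values agree. The $A$-derivative of the first is $-\xi_0^3(1+O(\xi_0))\neq0$, and that of the second is zero. By the implicit function theorem the two curves coincide for some real $A=A_0+O(\e)$, and then $m=m_0+O(\e)$.

\emph{Step 3: the complex neighbourhood.} Let $\e_1=\e/(1+V_0)^2$. From $P=0$ and $(Q_V+c_1Q_Z)c_1=P_Zc_1+P_V$ we obtain
\[
\frac{1-Z_*^2}{1-V_*^2}=\e_1+O(\e^2),\qquad P_V=2\e_1+O(\e^2),\qquad c_1=\tfrac32\e_1+O(\e^2).
\]
Also $c_2=O(\e)$. Up to errors $O\big((\e+|\xi|)(\e+|\xi|^2)\big)$, we therefore have $Z_\xi=\frac32\e_1+3A_0\xi^2$ and $(1-Z^2)/(1-V^2)=\e_1$. If $\xi_0$ and $\delta_0$ are small, then on the rectangle $|\re\xi|\le2\xi_0$, $|\im\xi|\le\delta_0\e^{1/2}$ this gives
\[
\re Z_\xi\ge\tfrac43\e_1+2A_0|\xi|^2,\qquad \Big|\frac{1-Z^2}{1-V^2}\Big|\le\tfrac76\e_1+A_0|\xi|^2 .
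\]
Hence $|g-1|\le\frac78$ there. Since the rectangle is convex, we also have $|Z(\xi)-Z(\xi')|\ge\e_1|\xi-\xi'|$. So $Z$ is univalent, and its image contains the disc of radius $\delta_0\e_1\e^{1/2}$ about $Z(\xi)$ for each real $\xi$ with $|\xi|\le\frac32\xi_0$. These centres cover a fixed interval around $1$. Near the rest of $[0,1]$, on a fixed complex neighbourhood, the regular solution differs by $O(\e)$ from that of Step 1. This proves the lemma.
\end{proof}

\subsection{The initial approximation and its domain}

\subsubsection{Coordinates adapted to the bubbles}
Set
\[
\tau=H=e^{\gamma s},\qquad h=\frac1{\gamma\tau},\qquad y=\int_0^Z\frac{1-V^2}{(1-ZV)^2}\,dZ,\qquad v=\frac{Z-V}{1-ZV}.
\]
By Lemma \ref{lem:V}, $\re(dy/dZ)\ge c$. So $Z\mapsto y$ is odd and univalent, and its image contains the $2\rho$-neighbourhood of $[-y_1,y_1]$, where $y_1=y(1)$ and $\rho=cp^{-3/2}$. From now on $v$ is an odd holomorphic function of $y$ on this neighbourhood. Differentiating, we find
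\begin{equation}\label{v}
v(\pm y_1)=\pm1,\qquad v'=g,\qquad \re v'\ge c .
\end{equation}
We also have
\[
ds=\frac{-dt+V\,dr}{t(1-ZV)},\qquad dy-v\,ds=\frac{dr-V\,dt}{t(1-ZV)},
\]
so that $ds^2-(dy-v\,ds)^2=h^2\omega^2(dt^2-dr^2)$. Let $D=\partial_s+v\partial_y$ and $\varrho=r^n\omega^\e$. By conformal invariance in two dimensions,
\[
\partial_t(\varrho U_t)-\partial_r(\varrho U_r)=h^2\omega^2\big[(D+v')(\varrho DU)-\partial_y(\varrho U_y)\big].
\]
Taking $U=H$ and using \eqref{phase}, we get $(D+v')\varrho=-\gamma\varrho$. Moreover $hD\tau=1$, $Dh=-\gamma h$ and $(hD)^2=h^2(D^2-\gamma D)$. It follows that the radial function $u=(2\omega^2/p)^{1/(p-1)}U$ solves \eqref{nlw} if and only if
\begin{equation}\label{eq}
\mathcal N(U):=(hD)^2U+f(U)-h^2\cA U=0,\qquad \cA=\cA_0-q,\quad \cA_0=\partial_y^2+B\partial_y .
\end{equation}
Here $B=\partial_y\log\varrho$ and $q=(h\omega)^{-2}\omega^{-\mu}(\partial_t^2-\Delta)\omega^\mu$. By homogeneity they depend on $y$ only, and $yB$ and $q$ are even and holomorphic. The initial approximation is $U=w(\tau)$, whose error is $h^2qw$.

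\subsubsection{The complex domain}
Let $\nu$ be the outer unit normal of the $\rho$-neighbourhood of $[-y_1,y_1]$. A boundary point has the form $y=y_0+\rho\nu$, where $y_0\in[-y_1,y_1]$ and either $\re\nu=0$ or $y_0=y_1\operatorname{sgn}\re\nu$. By \eqref{v},
\[
\re(\bar\nu v(y))=v(y_0)\re\nu+\int_0^\rho\re v'(y_0+\varsigma\nu)\,d\varsigma\ge|\re\nu|+c\rho .
\]
We approximate this neighbourhood in $C^1$ by a smooth convex domain $\cO\supset[-y_1,y_1]$, symmetric in both axes, for which the inequality holds with a smaller $c$.

Let $\psi$ be the conformal map of the unit disc onto $\cO$ with $\psi(0)=0$ and $\psi'(0)>0$. It is odd, real on the real axis, and smooth up to the boundary with $\psi'\ne0$. We identify $\partial\cO$ with the circle $|\zeta|=1$. There $\sigma=1/(\zeta\psi'(\zeta))$ is a positive multiple of $\bar\nu$, so
\begin{equation}\label{out}
\re(\sigma v)\ge|\re\sigma|+cp^{-3/2}|\sigma|\qquad\text{on }\partial\cO .
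\end{equation}

Let $\cH^l$ be the space of holomorphic functions $\phi$ on $\cO$ with $\phi\circ\psi=\sum_{j\ge0}\phi_j\zeta^j$ and $\|\phi\|_l^2=\sum(1+j)^{2l}|\phi_j|^2<\infty$. It is a closed subspace of the Sobolev space $H^l$ of the circle, whose norm we denote in the same way. We write $\cH^l_e$ for the even functions, and we put
\[
\cH_e^\infty=\bigcap_l\cH_e^l,\qquad X^l=\cH_e^{l+1}\times\cH_e^l,\qquad X=X^0 .
\]
A function is called real if it is real for real $y$. With $\Lambda=1+\zeta\partial_\zeta$ we have $\partial_y=\sigma(\Lambda-1)$ on the circle. Note that $\cA_0$ maps $\cH_e^{l+2}$ to $\cH^l_e$, since $\phi_y(0)=0$ for even $\phi$.

\section{The modulation problem}\label{sec:mod}

Constants may now depend on $p$. We write $O(h^j)$ for a function all of whose derivatives in $y$, or along the circle, are bounded by multiples of $h^j$ as $s\to\infty$. We write $\tO(h^j)$ if an additional power of $s$ is allowed.

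Let $c_*=(1+\e)^{-1/2}$. Slow modulations will be described by the system
\begin{equation}\label{slow}
D\alpha=-\gamma\alpha+b,\qquad Db=c_*^2\cA_0\alpha ,
\end{equation}
which we write as $\partial_s(\alpha,b)=\mathbf A(\alpha,b)$.

\begin{lemma}\label{lem:slow}
For each integer $l\ge0$, system \eqref{slow} defines a strongly continuous semigroup $e^{s\mathbf A}$ on $X^l$, which is compact for $s>0$. The resolvent of $\mathbf A$ is meromorphic on $\C$.
\end{lemma}

\begin{proof}
Let $0<c_0\le1$. By \eqref{out}, the flow of the vector field $-(v-c_0)$ maps $\overline\cO$ into $\cO$ at every positive time. Composition with this flow is bounded on $\cH^l$, locally uniformly in time, by Littlewood's subordination principle and the chain rule. It is continuous in time on polynomials. So it is a strongly continuous semigroup with generator $-(v-c_0)\partial_y$. By Montel's theorem it is compact at positive times.

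The map $(\alpha,b)\mapsto(\alpha(0),z)$, where $z=b+c_*\alpha_y$, is an isomorphism of $X^l$ onto $\C\times\cH^l$, because $b$ and $c_*\alpha_y$ are the even and odd parts of $z$. It turns \eqref{slow} into
\[
\partial_sz=-(v-c_*)z_y+(c_*B-\gamma-v')c_*\alpha_y,\qquad \partial_s\alpha(0)=-\gamma\alpha(0)+b(0).
\]
This is a bounded perturbation of the above semigroup with $c_0=c_*$. A bounded perturbation of a compact semigroup is compact, and its generator has compact resolvent \cite[Sections 2.3 and 3.1]{P}.
\end{proof}

Fix a strip around the real axis in which $w$ is holomorphic. Let $\cP_j$ be the set of finite sums of terms $h^is^{i'}\mathsf a(\theta)\mathsf b(y)$ with $i\ge j$ and $i'\ge0$. Here $\mathsf a$ is real, $4L$-periodic and holomorphic in the strip, and $\mathsf b\in\cH_e^\infty$ is real.

\begin{lemma}\label{lem:poly}
If $g\in\cP_j$ is independent of $\theta$, then some $\varphi\in\cP_j$, independent of $\theta$, solves
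\[
\mathcal M\varphi:=(1+\e)(D^2-\gamma D)\varphi-\cA_0\varphi=g .
\]
\end{lemma}

\begin{proof}
For $\alpha=h\varphi$ and $b=hD\varphi$ the equation is \eqref{slow} with the forcing $(0,c_*^2hg)$. A forcing term $e^{\lambda_0s}s^i\bg$ has the particular solution
\[
\operatorname*{Res}_{\lambda=\lambda_0}\ i!\,(\lambda-\lambda_0)^{-i-1}e^{\lambda s}(\lambda-\mathbf A)^{-1}\bg .
\]
This is $e^{\lambda_0s}$ times a polynomial in $s$. Its coefficients lie in every $X^l$, since the resolvents on these spaces agree for large $\re\lambda$ and hence everywhere. They are real if $\lambda_0$ and $\bg$ are.
\end{proof}

We can now improve the initial approximation.

\begin{proposition}\label{prop:app}
For large $s$ there are smooth functions $U_*(s),\Psi(s)$, with values in the real elements of $\cH_e^\infty$, such that $\mathcal N(U_*)=\tO(h^9)$, $\mathcal N'(U_*)\Psi=\tO(h^9)$ and
\begin{equation}\label{app}
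\begin{aligned}
U_*&=w(\tau)+\tO(h),& hDU_*&=\Psi+\tO(h^2),\\
\Psi&=w'(\tau)+\tO(h),& hD\Psi&=-f(U_*)+\tO(h^2).
\end{aligned}
\end{equation}
\end{proposition}

\begin{proof}
We take $U_*=\mathcal W(\tau+\varphi,s,y)$, where $\mathcal W(\theta,s,y)\in w+\cP_2$ and $\varphi(s,y)\in\cP_1$. This makes sense for large $s$, since $\varphi\to0$. Then $\mathcal N(U_*)=\mathcal E(\tau+\varphi,s,y)$, where $\mathcal E$ is obtained from $\mathcal N(\mathcal W)$ by the substitutions
\[
hD\mapsto(1+hD\varphi)\partial_\theta+hD,\qquad \partial_y\mapsto\partial_y+\varphi_y\partial_\theta .
\]
Let $\mathcal L=\partial_\theta^2+f'(w)$. Then $\mathcal Lw'=0$ and $\mu\mathcal Lw=-2w''$, so a second solution of $\mathcal L\phi=0$ is $\theta w'+\mu w$, which is not periodic. On periodic functions the range of $\mathcal L$ is therefore the orthogonal complement of $w'$. Solutions remain holomorphic in the strip, because the equation is linear.

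The choice $\varphi=0$, $\mathcal W=w+\frac\mu2h^2q\,\mathcal V_0$, where $\mathcal L\mathcal V_0=-2w/\mu$, is possible since $\int ww'=0$. It gives $\mathcal E\in\cP_3$.

Suppose that $\mathcal E\in\cP_j$ with $j\ge3$. Add to $\varphi$ a function $\varphi_1\in\cP_{j-2}$ independent of $\theta$, and add to $\mathcal W$ the function $\mu\beta w+\mathcal V$, where $\beta=hD\varphi_1$ and $\mathcal V\in\cP_j$. The expression $\mathcal E$ is a polynomial in $\mathcal W-w$, $hD\varphi$, $h\varphi_y$ and their derivatives. These quantities are of order $h^2$ and their increments are of order $h^{j-1}$. Modulo $\cP_{j+1}$, the increment of $\mathcal E$ therefore comes from its linear part, and it equals
\[
\mathcal L\mathcal V+\beta(\mu\mathcal Lw+2w'')+\big((1+2\mu)hD\beta-h^2\cA_0\varphi_1\big)w'=\mathcal L\mathcal V+h^2(\mathcal M\varphi_1)\,w' .
\]
By Lemma \ref{lem:poly} we can choose $\varphi_1$ to cancel the projection of $\mathcal E$ on $w'$. We then choose $\mathcal V$ to cancel the rest. This gives $\mathcal E\in\cP_{j+1}$, and after finitely many steps $\mathcal E\in\cP_9$.

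Finally put $\Psi=\mathcal W_\theta(\tau+\varphi,s,y)$. Then $\mathcal N'(U_*)\Psi=\mathcal E_\theta(\tau+\varphi,s,y)$, and \eqref{app} follows from $\mathcal W\in w+\cP_2$ and $\varphi\in\cP_1$.
\end{proof}

\section{The inner linear problem}\label{sec:inner}

Freezing the slow variables in $\mathcal N'(w)$ leads to Hill's equation
\begin{equation}\label{hill}
\phi''+(W+k^2)\phi=0,\qquad W=f'(w)=2w^{p-1},\qquad k\in\C .
\end{equation}
The potential $W$ is even and has period $2L$. Let $e^{2L\Gamma(k)}$ be the spectral radius of the monodromy matrix over this period. The next lemma expresses the fact that $W$ is close to the reflectionless potential of the line bubble.

\begin{lemma}\label{lem:hill}
There is an absolute constant $C$ such that, for all large $p$ and all $k\in\C$,
\[
\Gamma(k)\le|\im k|+Cp^{-2}(\log p)\,|k| .
\]
\end{lemma}

\begin{proof}
All constants in this proof are absolute. Put $A=p(p+1)/4$, so that $Aw'^2=1-w^{p+1}$. It follows that $|w'|\le2/p$ and $p/2\le L\le p$. On $(0,L)$ the function $\artanh\sqrt{1-w^{p+1}}$ has derivative at least $1$. Hence $w^{p+1}\le\sech^2\theta$ and $w^{p-2}\le\sech\theta$ there. For $\Upsilon=w^{p-1}(1-w^2)$ we get
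\begin{equation}\label{ups}
|\Upsilon'|\le Cp^{-1}(1+\theta)e^{-\theta}\qquad\text{on }[0,L].
\end{equation}
Let $\phi_e,\phi_o$ solve \eqref{hill} with Cauchy data $(1,0)$ and $(0,1)$ at $\theta=0$. Duhamel's formula and Gronwall's inequality give
\begin{equation}\label{gron}
|\phi_e|+|\phi_o|\le C(1+\theta)e^{|\im k|\theta}\qquad\text{on }[0,L].
\end{equation}
Put $J=\phi_e\phi_o$ and $I=\phi_e'\phi_o'+k^2\phi_e\phi_o$, both evaluated at $\theta=L$. Since $W$ is even, half the trace of the monodromy matrix is $\Delta(k)=(\phi_e\phi_o'+\phi_e'\phi_o)(L)$ \cite[Chapter 1]{MW}. The Wronskian equals $1$, so
\begin{equation}\label{disc}
\Delta^2-1=4J(I-k^2J).
\end{equation}

For a solution $\phi$ of \eqref{hill} consider the quadratic form
\[
E=k^2\big(\phi'^2+(W+k^2)\phi^2\big)+A\big((w'\phi'-w''\phi)^2+k^2w'^2\phi^2\big).
\]
Using $(w'\phi'-w''\phi)'=-k^2w'\phi$, we find
\[
E'=k^2(W+2Aw'^2)'\phi^2=2k^2\Upsilon'\phi^2 .
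\]
Apply the associated bilinear identity to the pair $\phi_e,\phi_o$. The form vanishes at $\theta=0$. At $\theta=L$ we have $w=w''=W=0$ and $Aw'^2=1$, so it equals $(1+k^2)I$. For real $k$, \eqref{ups} and \eqref{gron} then yield
\[
|I|=\frac{2k^2}{1+k^2}\Big|\int_0^L\Upsilon'\phi_e\phi_o\,d\theta\Big|\le\frac{Ck^2}{p(1+k^2)} .
\]
By \eqref{disc}, $\sinh^2(2L\Gamma)=(\Delta^2-1)_+\le I^2/k^2$. Therefore
\begin{equation}\label{real}
\Gamma(k)\le\frac{C|k|}{p^2(1+k^2)},\qquad k\in\R .
\end{equation}

At $k=0$ we have $\phi_o=-\frac p2w'$ and $\phi_e=w+\theta w'/\mu$, so $J(0)=-\frac{p-1}{p+1}L$. The function $J$ is entire and even in $k$, and $|J|\le CL^2$ for $|k|\le1/L$ by \eqref{gron}. For $|k|\le p^{-2}$ the Schwarz lemma gives $|J(k)-J(0)|\le CL^4|k|^2\le C$. For real $k$ in this range the right side of \eqref{disc} is thus nonpositive, and $\Gamma(k)=0$.

Finally, $2L\Gamma$ is the Green function of $\C\setminus[-1,1]$ composed with the entire function $\Delta$, so it is continuous and subharmonic. Since $\Delta(k)e^{-2L|\im k|}$ is bounded for fixed $p$, the function $\Gamma(k)-\im k$ is bounded above in the upper half plane. Consequently
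\[
\Gamma(k)-\im k\le\frac1\pi\int_{\R}\frac{\im k}{|k-k'|^2}\,\Gamma(k')\,dk' .
\]
By \eqref{real}, the part $|k'|\le2|k|$ contributes at most $Cp^{-2}|k|$. The rest contributes at most
\[
Cp^{-2}|k|\int_{p^{-2}}^\infty\frac{dk'}{k'(1+k'^2)}\le Cp^{-2}(\log p)|k| .
\]
As $\Gamma$ is even, the proof is complete.
\end{proof}

We now fix $p$ so large that Lemma \ref{lem:hill} and \eqref{out} imply
\begin{equation}\label{win}
\Gamma(i\sigma\kappa)<\kappa\re(\sigma v)\qquad\text{on }\partial\cO,\text{ for all }\kappa>0 .
\end{equation}
This is possible because $p^{-2}\log p=o(p^{-3/2})$.

To obtain estimates that are uniform as $\kappa\to0$, we use the periodic frame
\[
G_0(\theta)=\begin{pmatrix}w'&\mu w\\ w''&(1+\mu)w'\end{pmatrix}.
\]
Its determinant $\mathsf d=(1+\mu)w'^2+\mu wf(w)$ is constant by \eqref{w}. The functions $wf(w)$ and $w'^2$ have the same mean, so the mean of $w'^2/\mathsf d$ is $c_*^2$.

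If $\phi$ solves \eqref{hill} with $k=i\sigma\kappa$, and $(\phi,\phi')^T=G_0(a,b)^T$, then $\bz=e^{-\kappa\sigma v\theta}(\kappa a,b)^T$ solves $\bz'=\kappa N\bz$, where
\[
N(\theta,\zeta,\kappa)=-\sigma v\,\mathrm{Id}+\begin{pmatrix}0&1\\0&0\end{pmatrix}+\frac{\sigma^2}{\mathsf d}\begin{pmatrix}-\mu\kappa w\\ w'\end{pmatrix}\begin{pmatrix}w'&\mu\kappa w\end{pmatrix}.
\]

\begin{lemma}\label{lem:sym}
There is a positive definite Hermitian matrix $S(\theta,\zeta,\kappa)$, smooth for $\kappa\ge0$ and $4L$-periodic in $\theta$, such that
\[
S_\theta+\kappa(SN+N^*S)=-\kappa\,\mathrm{Id}.
\]
\end{lemma}

\begin{proof}
Let $Y(\theta',\theta)$ be the propagator of $\bz'=\kappa N\bz$. For $\kappa>0$ it decays exponentially by \eqref{win}, and $S=\kappa\int_\theta^\infty Y^*Y\,d\theta'$ has the stated properties. It remains to examine $\kappa=0$.

Write $Y(\theta+4L,\theta)=\mathrm{Id}+\kappa M$, where $M$ is smooth for $\kappa\ge0$. Splitting off the first period of the integral, we get
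\[
-(M^*S+SM+\kappa M^*SM)=\int_\theta^{\theta+4L}Y^*Y\,d\theta' .
\]
At $\kappa=0$ the matrix $M/4L$ is the mean of $N$. Its eigenvalues are $-\sigma(v\pm c_*)$, which have negative real parts by \eqref{out}. So at $\kappa=0$ the last equation is a Lyapunov equation with a unique, positive definite solution. By Cramer's rule, $S$ is smooth up to $\kappa=0$.
\end{proof}

\section{Solution of the nonlinear problem: proof of Theorem \ref{main}}\label{sec:proof}

\subsection{Set up of the fixed point argument}

\subsubsection{The linearized system}
We look for a solution of \eqref{eq} in the form $U=U_*+\phi$. We put $\varpi=hD\phi$ and $\bx=(\phi,\varpi)\in X$. The linearized equation is
\begin{equation}\label{lin}
hD\phi=\varpi,\qquad hD\varpi=-f'(U_*)\phi+h^2\cA\phi .
\end{equation}
We use $s$ and $\tau$ interchangeably as time, so that $\partial_\tau=h\partial_s$ and $\partial_\tau h=-\gamma h^2$. The function $z=\varpi+h\phi_y$ satisfies
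\begin{equation}\label{high}
\partial_\tau z=-(v-1)hz_y-f'(U_*)\phi+h(B-\gamma-v')h\phi_y-h^2q\phi .
\end{equation}
As in Lemma \ref{lem:slow}, in the unknowns $(\phi(0),z)$ the system is a bounded perturbation of a composition semigroup, now with $c_0=1$. It therefore has a propagator $\Phi(s',s)$, $s'\ge s$, on each $X^l$ with integer $l\ge0$. It suffices to prove the estimates below for smooth data.

For low frequencies we write $\bx=G(a,b)^T$, where $G=G_0(\tau)+\tO(h)$ has the columns
\[
e_1=(\Psi,\,hD\Psi)^T,\qquad e_2=(\mu U_*,\,(1+\mu)hDU_*)^T .
\]
Let $M_*=\left(\begin{smallmatrix}0&1\\-f'(U_*)&0\end{smallmatrix}\right)$. By Proposition \ref{prop:app} and the identity $\mu p=2+\mu$,
\[
hDe_1-M_*e_1=(0,\,h^2\cA\Psi+\tO(h^9))^T,\qquad hDe_2-M_*e_2=-e_1+\tO(h^2).
\]
Hence \eqref{lin} becomes
\begin{equation}\label{ab}
hD\binom ab=\binom b0+\tO(h^2)b+G^{-1}\binom01\Big[h^2\big(\Psi\cA_0a+2\Psi_ya_y+\mu\cA(U_*b)\big)+\tO(h^9)a\Big].
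\end{equation}
Note that $G^{-1}(0,1)^T=\mathsf d^{-1}(-\mu w,w')^T+\tO(h)$, with $w$ and $w'$ evaluated at $\tau$.

\subsubsection{Operators on the circle}
Let $K=h\Lambda$. For a symbol $\mathsf s(\zeta,\kappa)$, define $\Op(\mathsf s)\zeta^j=\mathsf s(\zeta,h(1+j))\zeta^j$ for $j\in\mathbb Z$. If the symbols are bounded together with all their derivatives, then $\Op(\mathsf s)$ is uniformly bounded on $L^2$. Moreover
\[
\Op(\mathsf s)\Op(\mathsf s')-\Op(\mathsf s\mathsf s')\quad\text{and}\quad \Op(\mathsf s)^*-\Op(\mathsf s^*)
\]
have norm at most $Ch$. For $\chi\in C_c^\infty(\R)$, a smooth function $\mathsf c(\zeta)$ and any $i$, we also have
\begin{equation}\label{comm}
\big\|(1+K^2)^i[\chi(K),\mathsf c](1+K^2)^i\big\|_{H^l\to H^l}\le Ch\|\partial_\zeta\mathsf c\|_{C^{i'}}
\end{equation}
for some $i'=i'(i,l)$. These standard facts \cite{Z} follow by expanding in powers of $\zeta$ and using $\chi(K)\zeta^j=\zeta^j\chi(K+jh)$.

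On the circle we have
\[
h\partial_y=\sigma(K-h),\qquad h^2\cA_0=\sigma^2K^2+O(h)K+O(h^2),\qquad \partial_\tau K=-\gamma hK,
\]
and $K\mathsf c=\mathsf cK+O(h)$ whenever $\mathsf c=O(1)$. Apply $K$ to the first row of \eqref{ab} and put $\bz=(Ka,b)^T$. This gives
\begin{equation}\label{low}
\partial_\tau\bz=\Op(\kappa N+\kappa N_1+N_2)\bz+O(h)\,ha .
\end{equation}
Here $N=N(\tau,\zeta,\kappa)$ is the matrix of Section \ref{sec:inner}. The matrices $N_1$ and $N_2$ are polynomials in $\kappa$, with coefficients $\tO(h)$ and $O(h)$ respectively.

\subsubsection{The norms}
For $l\in\{0,\frac12,1\}$ we use the time dependent norms
\[
|\bx|_l=\|K(1+K)^{-1}a\|_l+\|b\|_l+\|K\phi\|_l .
\]
In particular $\|ha\|_l\le2|\bx|_l$ and $\|\phi\|_{l+1}\le h^{-1}|\bx|_l$. Let $\kappa_0\ge1$ be a constant to be chosen. Take a smooth cutoff $0\le\chi\le1$, equal to $1$ on $[-\kappa_0,\kappa_0]$ and supported in $[-2\kappa_0,2\kappa_0]$. The superscripts $\flat$ and $\sharp$ denote the application of $\chi(K)$ and $1-\chi(K)$.

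\begin{lemma}\label{lem:norm}
For large $s$, uniformly in $s$,
\[
|\bx|_l\simeq\|\bz^\flat\|_l+\|z^\sharp\|_l,\qquad \|K(1+K)^{-1}z\|_l\le C|\bx|_l,\qquad \|\phi^\sharp\|_l\le C_0\|z^\sharp\|_l+Ch|\bx|_l ,
\]
where $C_0$ does not depend on $\kappa_0$.
\end{lemma}

\begin{proof}
Since $G_0(\tau)$ is independent of $y$, \eqref{comm} gives
\begin{equation}\label{Gcomm}
\|(1+K)[\chi(K),G](a,b)^T\|_l\le h^{1/2}|\bx|_l .
\end{equation}
Multiplication by $G^{\pm1}$ is uniformly bounded on $\cH^l$ and on $\cH^{l+1}$. Up to errors $Ch^{1/2}|\bx|_l$, we therefore have
\[
\|K\bx^\flat\|_l\le C\|\bz^\flat\|_l,\qquad \|\bx^\sharp\|_l\simeq\|(a,b)^\sharp\|_l .
\]
Next, $\varpi^\sharp$ is even and $(h\phi_y)^\sharp$ is odd, so they are orthogonal. By \eqref{comm}, $(h\phi_y)^\sharp$ differs from $\sigma(K-h)\phi^\sharp$ by at most $Ch|\bx|_l$. Up to this error,
\[
\|z^\sharp\|_l\simeq\|\varpi^\sharp\|_l+\|K\phi^\sharp\|_l ,
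\]
with constants independent of $\kappa_0$. Now $K\le2\kappa_0$ on the frequencies of the $\flat$ parts, and $K\ge1$ on those of the $\sharp$ parts. The three assertions follow by splitting each function into these parts and absorbing the errors.
\end{proof}

\subsection{Estimates for the linearized system}

\subsubsection{The energy estimate}
\begin{proposition}\label{prop:energy}
For a suitable $\kappa_0$, for large $s$ and for $s\le s'\le s+1$,
\[
|\Phi(s',s)\bx|_0\le C|\bx|_0,\qquad |\Phi(s+1,s)\bx|_{1/2}\le C|\bx|_0 ,
\]
with $C$ independent of $s$.
\end{proposition}

\begin{proof}
Let $l\in\{0,\frac12\}$, and let $\bx$ solve \eqref{lin}.

\emph{High frequencies.} Apply $1-\chi(K)$ to \eqref{high}. By \eqref{comm}, Lemma \ref{lem:norm} and $f'(U_*)=W(\tau)+\tO(h)$,
\[
\big\|\partial_\tau z^\sharp+(v-1)\sigma Kz^\sharp+f'(U_*)\phi^\sharp\big\|_l\le Ch^{1/2}|\bx|_l .
\]
By \eqref{out}, $\re((v-1)\sigma)>0$. Since $z^\sharp$ has only nonnegative frequencies, G\aa rding's inequality gives
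\[
\partial_\tau\|z^\sharp\|_l^2\le-ch\|z^\sharp\|_{l+1/2}^2+C_1\|z^\sharp\|_l^2+Ch|\bx|_l^2 ,
\]
where $c$ and $C_1$ do not depend on $\kappa_0$. We have $h\|z^\sharp\|^2_{l+1/2}\ge\kappa_0\|z^\sharp\|_l^2$. Fixing $\kappa_0=1+2C_1/c$, we can absorb the middle term.

\emph{Low frequencies.} Let $\by=\Lambda^l\bz^\flat$, and apply $\chi(K)$ and then $\Lambda^l$ to \eqref{low}. On the whole circle we read $\Lambda^l$ as the multiplier $(1+|j|)^l$. The commutators with $\chi(K)$ and the terms containing $N_2$, $ha$ or $\partial_\tau\chi(K)$ are at most $Ch|\bx|_l$. This follows from \eqref{comm} and from $\|(1+K)^{-1}\bz\|_l\le C|\bx|_l$. The commutators with $\Lambda^l$ are at most $C\|K\bz^\flat\|_{l-1}\le Ch|\bx|_l$. Thus
\[
\|\partial_\tau\by-\Op(\kappa N)\by\|_0\le Ch^{1/2}\|K\by\|_0+Ch|\bx|_l .
\]
The frequencies of $\by$ lie in $0\le\kappa\le2\kappa_0$. Outside this range we modify $N$ and the matrix $S$ of Lemma \ref{lem:sym}, so that $N$ has compact support in $\kappa$, while $S$ stays positive definite and equals $\mathrm{Id}$ for large $|\kappa|$.

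Put $\mathsf E=\re\langle\Op(S)\by,\by\rangle$, with $S$ evaluated at $\theta=\tau$. Using the symbols $S^{\pm1/2}$, we see that $\mathsf E\simeq\|\by\|_0^2$ for small $h$. The symbolic calculus and Lemma \ref{lem:sym} give
\[
\partial_\tau\mathsf E\le-\langle K\by,\by\rangle+Ch^{1/2}\|K\by\|_0\|\by\|_0+Ch|\bx|_l^2\le-\tfrac12h\|\bz^\flat\|_{l+1/2}^2+Ch|\bx|_l^2 .
\]
In the last step we used $\|K\by\|_0^2\le2\kappa_0\langle K\by,\by\rangle$.

Add the two estimates and divide by $h$. The quantity $\mathsf E_l=\mathsf E+\|z^\sharp\|_l^2$ is equivalent to $|\bx|_l^2$ and satisfies
\[
\partial_s\mathsf E_l+c|\bx|_{l+1/2}^2\le C\mathsf E_l .
\]
For $l=0$ this proves the first bound. It also provides a time in $[s,s+1]$ at which $|\bx|_{1/2}\le C|\bx(s)|_0$. From that time on we use the case $l=\frac12$.
\end{proof}

\subsubsection{The limit of the propagator}
Let $X_s$ be the space $X$ with the norm $|\cdot|_0$ at time $s$. Define $R_s:X_s\to X$ and $E_s:X\to X_s$ by
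\[
R_s\bx=\chi(K)(ha,b),\qquad E_s(\alpha,b)=G\,\chi(K)(\alpha/h,b)^T .
\]
These maps are uniformly bounded, and $R_sE_s=\chi(K)^2$. By \eqref{Gcomm} with $\chi^2$ in place of $\chi$,
\begin{equation}\label{ER}
|\bx-E_sR_s\bx|_0\le Ch^{1/2}|\bx|_{1/2}.
\end{equation}
Write $\Phi_s=\Phi(s+1,s)$, and let $\bT=e^{\mathbf A}$ be the compact operator on $X$ given by Lemma \ref{lem:slow}.

\begin{lemma}\label{lem:limit}
As $s\to\infty$, $\ \|\Phi_s-E_{s+1}\bT R_s\|_{X_s\to X_{s+1}}\to0$.
\end{lemma}

\begin{proof}
By \eqref{ER} and Proposition \ref{prop:energy}, it suffices to show that $R_{s+1}\Phi_s-\bT R_s\to0$ in norm. Take $s_j\to\infty$ and solutions $\bx_j$ of \eqref{lin} with $|\bx_j(s_j)|_0=1$. Let $(\alpha_j,b_j)(s')$ be the value of $(ha,b)$ at time $s_j+s'$, for $0\le s'\le1$. These functions are bounded in $\cH^0\times\cH^0$. By \eqref{ab},
\[
D\alpha_j=-\gamma\alpha_j+b_j+o(1),\qquad Db_j=\mathsf d^{-1}w'(\tau)^2\cA_0\alpha_j+o(1),
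\]
uniformly in $H^{-2}$ of the circle.

By the Arzel\`a--Ascoli theorem, a subsequence converges in $C([0,1];H^{-1})$ to some $(\alpha,b)$. The factor $\mathsf d^{-1}w'(\tau)^2$ converges weakly-$*$ to its mean $c_*^2$, so $(\alpha,b)$ solves \eqref{slow}. The functions $\chi(K)(\alpha_j,b_j)(s')$ are bounded in $X$, and hence converge weakly in $X$ to $(\alpha,b)(s')$. The limit is thus bounded in $X$ and is a classical solution inside $\cO$. Integrating along the flow in the proof of Lemma \ref{lem:slow} and using Gronwall's inequality, we find that such a solution is determined by its initial value. So $(\alpha,b)(1)=\bT(\alpha,b)(0)$.

Since $\bT$ is compact, $\bT R_{s_j}\bx_j(s_j)\to(\alpha,b)(1)$ strongly in $X$. The sequence $R_{s_j+1}\bx_j(s_j+1)$ is bounded in $X^{1/2}$ by Proposition \ref{prop:energy}, so it converges strongly in $X$ to the same limit. As the sequences were arbitrary, the lemma follows.
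\end{proof}

\subsection{Solution of the fixed point problem}

\subsubsection{A right inverse}
The nonzero spectrum of $\bT$ is discrete. Choose $\vartheta\in(e^{-6\gamma},e^{-5\gamma})$ such that the circle of radius $\vartheta$ avoids it. For continuous $\bx:[s_0,\infty)\to X$ put
\[
\|\bx\|_*=\sup_{s\ge s_0}\vartheta^{-s}|\bx(s)|_0 .
\]

\begin{lemma}\label{lem:inv}
For every large integer $s_0$ there is a linear map $\mathcal S$ such that $\mathcal S\bg$ solves \eqref{lin} on $[s_0,\infty)$, in the sense of Duhamel's formula, with the forcing $\bg$ added to $\partial_s\bx$. It preserves real functions and satisfies $\|\mathcal S\bg\|_*\le C\|\bg\|_*$, with $C$ independent of $s_0$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:energy} it is enough to solve
\begin{equation}\label{rec}
\bx_{j+1}=\Phi_j\bx_j+\bg_{j+1},\qquad j\ge s_0,
\end{equation}
in the norm $\sup_j\vartheta^{-j}|\cdot|_0$, for arbitrary sequences $(\bg_j)$ with $\bg_{s_0}=0$. Let $\Pi_-$ and $\Pi_+$ be the spectral projections of $\bT$ inside and outside the circle of radius $\vartheta$. Put
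\[
\by_j=\sum_{s_0\le i<j}\bT^{j-i}\Pi_-R_i\bg_i-\sum_{i\ge j}\bT^{j-i}\Pi_+R_i\bg_i,\qquad \bx_j=\bg_j+E_j\by_j .
\]
The map $(\bg_j)\mapsto(\by_j)$ is bounded in the weighted norms, uniformly in $s_0$, and $\by_{j+1}=\bT(\by_j+R_j\bg_j)$. Therefore
\[
\bx_{j+1}-\Phi_j\bx_j-\bg_{j+1}=E_{j+1}\bT\big(1-\chi(K)^2\big)\by_j+(E_{j+1}\bT R_j-\Phi_j)\bx_j .
\]
The self-adjoint operators $1-\chi(K)^2$ tend strongly to zero and $\bT$ is compact, so $\|\bT(1-\chi(K)^2)\|\to0$. Together with Lemma \ref{lem:limit}, this shows that for large $s_0$ the right side has at most half the norm of $(\bg_j)$. A Neumann series now solves \eqref{rec}. All the operators used commute with the conjugation $\phi\mapsto\overline{\phi(\bar y)}$.
\end{proof}

\subsubsection{Conclusion of the proof}
The equation $\mathcal N(U_*+\phi)=0$ is \eqref{lin} with the forcing
\[
\bg(\bx)=-h^{-1}\big(0,\ \mathcal N(U_*)+f(U_*+\phi)-f(U_*)-f'(U_*)\phi\big).
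\]
We have $|(0,\varpi)|_0\le C\|\varpi\|_0$ and $\|\phi\|_1\le h^{-1}|\bx|_0$. Also, $f$ is a polynomial and $\cH^1_e$ is a Banach algebra. Hence, when $|\bx|_0,|\bx'|_0\le h$,
\[
|\bg(0)|_0\le Ch^7,\qquad |\bg(\bx)-\bg(\bx')|_0\le Ch^{-3}\big(|\bx|_0+|\bx'|_0\big)|\bx-\bx'|_0 .
\]
Recall that $(\gamma h)^6\le\vartheta^s\le(\gamma h)^5$. For large $s_0$, the map $\bx\mapsto\mathcal S\bg(\bx)$ is therefore a contraction of the set of real functions with $\|\bx\|_*\le1$.

Its fixed point gives a solution $U$ of \eqref{eq} on $[s_0,\infty)\times\cO$, which is even, real and holomorphic in $y$. By the equation and Cauchy's estimates, $U$ is smooth in $(s,y)$. Near $y=0$ it is a smooth function of $s$ and $y^2$. Since $\sup_{\cO}|\phi|\le Ch^4$, we have $U=w(\tau)+O(h^{1/2})$.

The domain $\cO$ contains a neighbourhood of $[-y_1,y_1]$, and $h\simeq t^\gamma$ for real $y$. So $u=(2\omega^2/p)^{1/(p-1)}U$ is a real, radial, smooth solution of \eqref{nlw} in $\{0<t\le T,\ |x|<(1+\delta)t\}$ for small $T$ and $\delta$, and it satisfies \eqref{asym}. At $x=0$ we have $H=t^{-\gamma}$ and $\omega=\gamma t^{-1-\gamma}$. This proves (i).

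For (ii), multiply $(u,-u_t)(T,\cdot)$ by a smooth radial cutoff that equals $1$ for $|x|\le T$ and is supported in $|x|<(1+\delta)T$. Let $\tilde u$ be the solution with these data, and let $T_*$ be its life span. By finite speed of propagation,
\[
\tilde u(t,x)=u(T-t,x)\qquad\text{for } |x|\le T-t,\quad t<\min(T,T_*).
\]
Since $u(t,0)$ is unbounded as $t\to0$, we get $T_*\le T$. The continuation criterion \cite{So} then shows that $\|\tilde u(t)\|_{L^\infty}$ is unbounded as $t\to T_*$.

Finally, the solution of (i) in dimension four may be regarded as a solution in any dimension $d>4$ that is independent of the remaining variables. The same cutoff argument applies to it and proves the last assertion of the theorem. \qed

\end{document}
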